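\documentclass[aps,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\begin{document}

\title{Saturation of energy spreading in a two-dimensional magnetic metamaterial with tetramer disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a square array of split-ring resonators whose resonant frequencies are assigned at random to $2\times2$ units (tetramers). Simulations have suggested a disorder window in which the mean square displacement (MSD) grows as $t^{0.26}$. We prove that the MSD saturates once the frequencies and couplings carry independent tolerances, however small. The array is then exponentially dynamically localized over its whole spectrum. Apart from regularity of the distributions, the only requirement is that the bands of the two extreme ring types do not overlap. In the reported window this covers couplings $0<|\lambda|<0.245$, out of the stable range $|\lambda|<0.25$. All random variables are bounded, and the disorder may be arbitrarily dilute.
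\end{abstract}
\maketitle

{\em Introduction}. An array of inductively coupled split-ring resonators (SRRs) is one of the simplest magnetic metamaterials. Without losses, the charges on a square array obey
\be
\ddot q_n+\sum_{m\sim n}\lambda_{nm}\ddot q_m+\omega_n^2q_n=0 .
\ee
The energy density and its mean square displacement are
\be
h_n=\tfrac12\Big(\dot q_n^2+\dot q_n\sum_{m\sim n}\lambda_{nm}\dot q_m+\omega_n^2q_n^2\Big),\qquad
{\rm MSD}=\sum_n n^2h_n^2\Big/\sum_nh_n^2 .
\ee

In one dimension, correlations can defeat Anderson localization: the random dimer model spreads as $t^{3/2}$ \cite{DWP}. Mej\'{\i}a-Cort\'es and Molina \cite{MM} simulated the planar analogue, with $\omega_n$ constant on tetramers. They found saturation for $\omega_n\in[1,4]$ but ${\rm MSD}\sim t^{0.26}$ for $\omega_n\in[0.1,1]$, and conjectured resonant transmission through a tetramer as the cause.

Scaling theory predicts complete localization in the plane \cite{AALR}, but proofs were long confined to strong disorder or band edges \cite{AM,ASFH}. A recent preprint \cite{OAI} obtains pure point spectrum at every disorder for independent, uniformly distributed site energies. It does not cover correlated disorder, and it asserts neither exponential decay of eigenfunctions nor dynamical localization. Pure point spectrum alone does not bound the MSD.

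In this work we take
\be
\omega_n^2=w_{B(n)}+\sigma_n,\qquad \lambda_{nm}=\lambda+\sigma_{nm},
\ee
where the tetramers $B$ tile the lattice and all variables are independent. The $w_B$ have any common law whose support is an interval $[w_-,w_+]\subset(0,\infty)$. Atoms are allowed, so all but an arbitrarily small fraction of tetramers may share one background value. The tolerances $\sigma$ have a Lipschitz density $p$ that is positive exactly on $(-\epsilon,\epsilon)$ and has $\int p'^2/p<\infty$. An example is $p\propto(\epsilon^2-\sigma^2)^2$.

\medskip\noindent{\bf Theorem.} {\em Let $0<\epsilon<\min(|\lambda|,\frac14-|\lambda|,w_-)$ and
\be
\frac{w_+}{w_-}>\frac{1+4|\lambda|}{1-4|\lambda|}.\label{contrast}
\ee
There is $\xi<\infty$ such that every nonzero, finitely supported initial condition satisfies
\be
\E\sup_t\big(|q_n(t)|+|\dot q_n(t)|\big)\le Ce^{-|n|/\xi},\qquad \E\sup_t{\rm MSD}(t)<\infty .\label{main}
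\ee
The same holds if the units $B$ are single sites.}\medskip

For the two windows of Ref.~\cite{MM}, Eq.~(\ref{contrast}) reads $|\lambda|<99/404$ and $|\lambda|<15/68$.

Several ideas come from Ref.~\cite{OAI}: the Dirichlet energy of absorbing ports and its decrease under Cauchy closing, a hierarchy of rare resonant cells with a truncated Cauchy law, and weak probes paired with shifts of the potential. No result of that preprint is assumed. Our comparison for the cells (Lemma 2), the mechanism that destroys the conductance (Lemma 4) and the iteration of Lemma 6 are proved below. The last step follows Refs.~\cite{ASFH,Aiz}.

\medskip
{\em Homogeneous case}. Reversing $q_n$ on one sublattice, we may take $\lambda>0$. A uniform array with $\omega_n^2=w$ has the band $w/(1+4\lambda)\le\Omega^2\le w/(1-4\lambda)$.

A single detuned tetramer $B$ in this array is never transparent inside the band. It radiates into the wave vector $k$ with amplitude proportional to $\sum_{n\in B}q_ne^{-ik\cdot n}$. The isofrequency curve contains four points $(\pm k_x,\pm k_y)$ with $\sin k_x\sin k_y\neq0$, and the four corresponding linear forms are independent. If all vanished, then $q=0$ on $B$. The total field would then be the incident plane wave, which vanishes nowhere.

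Now fix $\zeta=\Omega^{-2}$. The stationary equation is $Hq=0$, where
\be
(Hq)_x=V_xq_x-\sum_{y\sim x}J_{xy}q_y,\qquad V_x=(\zeta\omega_x^2-1)/\lambda,\qquad J_{xy}=\lambda_{xy}/\lambda .
\ee
Condition (\ref{contrast}) says that the bands of $w_-$ and $w_+$ are disjoint. One of these two values therefore gives a potential $V_w$ with $|V_w|>4$, which acts as a wall. Changing the sign of $H$ and of $q$ on one sublattice if necessary, we take $V_w>4$. Until Eq.~(\ref{start}) we assume that the lowest possible potential satisfies
\be
V_{\min}<4(1+\epsilon/\lambda).\label{inside}
\ee

\medskip
{\em Disorder}. We make a few sites absorbing, bound the resulting conductance, and then remove the absorbers. All systems are finite, $|x|$ is the maximum norm on the lattice, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Real potentials always have a joint density, so all inverses exist almost surely. Constants $C,c$ may depend on $\zeta$ and the model, but not on the scales $\ell,L$ below.

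We use two known estimates for matrices $H$ with ${\rm Im}\,H\le0$ and $G=H^{-1}$. First, if $V_x,V_y$ are independent of each other and of the rest, with densities at most $\bar p$, then \cite{AM,ASFH}
\be
{\rm Prob}(|G(x,y)|>s)\le C\bar p/s.\label{weg}
\ee
Second, with a universal constant \cite[Lemma 3.1]{AENSS},
\be
{\rm Leb}\{s\in\mathbb R:\|M_1(H+s)^{-1}M_2\|_2>u\}\le C\|M_1\|_2\|M_2\|_2/u.\label{weak}
\ee

{\em Ports}. Allow ${\rm Im}\,V_x=-\gamma_x\le0$, and call $x$ a port if $\gamma_x>0$. With $Y={\rm diag}\sqrt{\gamma_x}$ we have ${\rm Im}\,G=G^*Y^2G$. Hence $S=1+2iYGY$ is symmetric and unitary, and $\|YGY\|\le1$. Define
\be
Q(f)=\tfrac12\sum_{x,y}|S_{xy}|^2|f_x-f_y|^2,\quad M(f)=\tfrac12\sum_{x,y}|S_{xy}|^2(f_x-f_y)^4,\quad T(U,W)=\sum_{x\in U,y\in W}|S_{xy}|^2 .
\ee
In $Q$, the function $f$ may be vector valued.

For a port $a$, let $A$ be $S$ with row and column $a$ removed, and put $u=(S_{ja})_{j\ne a}$ and $t_a=\|u\|^2$. Subtract a constant so that $f_a=0$, and set
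\[
X_a=\sum_j|u_j|^2f_j,\quad e_a=\sum_j|u_j|^2|f_j|^2,\quad \mu_k=\sum_j|u_j|^2f_j^k,\quad e_a'=\mu_4+\|Z\bar u\|^2,
\]
where $Z_{ij}=(f_i-f_j)^2A_{ij}$. Then $\sum_ae_a=2Q$. Since the columns of $S$ are orthonormal, $\sum_ae'_a\le CM$.

\medskip\noindent{\bf Lemma 1.} {\em Change the potential at $a$ from $V$ to $V'$, and put $z=(V'-V)/(V'-\bar V)$ and $g=z/(1-zS_{aa})$. Then $|g|t_a\le2$ and
\be
\Delta Q=-2{\rm Re}(gW)-|g|^2|X_a|^2,\qquad \Delta M={\rm Re}(gW')+|g|^2(3\mu_2^2-4\mu_1\mu_3),\label{one}
\ee
where $W,W'$ do not depend on $V'$, $|W|\le e_a$ and $|W'|\le Ce_a'$. In particular $|\Delta Q|\le4|g|e_a$ and $|\Delta M|\le C|g|e'_a$.}

{\em Proof}. Write $G(a,a)=1/(V-\Sigma)$. The Schur formula gives
\be
A=A^\circ+\frac{2i\,yy^T}{V-\Sigma},\qquad u=\frac{2i\sqrt{\gamma_a}\,y}{V-\Sigma},\qquad S_{aa}=\frac{\bar V-\Sigma}{V-\Sigma},\label{schur}
\ee
with $A^\circ,y,\Sigma$ independent of $V$ and $\|y\|^2={\rm Im}\,\Sigma$. Hence $\Delta A=g\,uu^T$. By unitarity, $Q=\sum|f_i|^2-\sum|A_{ij}|^2f_i\cdot f_j$, which gives $\Delta Q$. Likewise $M=\sum f_i^4+\frac12\sum|A_{ij}|^2k_{ij}$, where
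\[
k_{ij}=(f_i-f_j)^4-f_i^4-f_j^4=2(f_i^2+f_j^2)(f_i-f_j)^2-2f_i^4-2f_j^4+2f_i^2f_j^2 .
\]
In $W'=\sum k_{ij}\bar A_{ij}u_iu_j$, the first term contributes at most $4\sqrt{\mu_4}\|Z\bar u\|$. The others contribute at most $C\mu_4$, because $\bar Au=-S_{aa}\bar u$ and $\|A\|\le1$. $\Box$\medskip

A {\em move} draws $z$ from the harmonic measure, seen from $0$, of a subdomain of the unit disc. Then $\E g=0$, so $A$ is a martingale and
\be
\E\Delta Q=-\kappa|X_a|^2,\qquad \kappa=\E|g|^2 .\label{gain}
\ee
For the whole disc, $V'$ is a real Cauchy variable of width $\gamma_a$, and $\kappa=1/t_a$. We call this move {\em closing}. If $z$ has instead a Lipschitz density on the unit circle, its Fourier series converges absolutely. Then $|\E g|\le C$ and $\E|g|^2\le C/t_a$, so
\be
|\E\Delta Q|\le Ce_a,\qquad \E(\Delta Q)^2\le Ce_a^2/t_a,\qquad|\E\Delta M|\le Ce_a'.\label{lip}
\ee
If $f$ takes values on a unit circle, then $e_a\le2|X_a|$, and a move has $\E(\Delta Q)^2\le64\kappa|X_a|^2$. Thus $(Q+B)^2$ decreases in the mean under moves whenever $B\ge32$.

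\medskip
{\em Traps}. For $\ell=2\cdot3^k$, tile the plane by nested cells of side $3\ell$, with the origin at a cell corner. The central square of side $\ell$ is the {\em core}, and the other sites form the {\em streets}. We write $P$ for quantities $\exp O(\ell^{2/3})$ and $N$ for quantities $\exp(\ell^{O(1)})$.

Place a fixed square cavity of tetramers in an infinite wall with potential $V_w$ and unit couplings. By (\ref{inside}), a large cavity has admissible parameters, with tolerances inside $(-\epsilon,\epsilon)$, that give a negative eigenvalue. Interpolating toward the wall values, we make the lowest eigenvalue zero. Its eigenfunction $\phi_\infty$ is positive and decays exponentially, and its values at neighbouring sites are comparable.

Let $o$ be a central site of the cavity, with potential $V_c$, and normalize $\phi_\infty(o)=1$. Centre the cavity in a core and put
\[
\delta=e^{-c_0\ell},\qquad I=\{\phi_\infty>\delta\}\setminus\{o\}.
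\]
Let $\partial I$ be the set of neighbours of $I$ outside $I\cup\{o\}$. For small $c_0$ it lies in the core, at distance at least $c\ell$ from the cavity.

With $o$ removed, the operator is strictly positive. Hence the Green function $G_I$ of $I$ decays exponentially, uniformly in $\ell$. Let $\phi$ solve $H\phi=0$ on $I$, with $\phi(o)=1$ and $\phi=0$ on $\partial I$. The difference $\phi_\infty-\phi$ is at most $\delta$ on $\partial I$ and on the cavity. By the maximum principle it is at most $4\delta/V_w$ on the rest of $I$. Together with Green's identity, this gives
\be
c\delta\le\phi(y)\le C\delta\quad(y\in I\text{ adjacent to }\partial I),\qquad \Big|V_c-\sum_{y\sim o}J_{oy}\phi(y)\Big|\le C\ell^2\delta^2 .\label{trap}
\ee

A {\em trap} is the following random core.
\begin{itemize}
\item The potentials on $I$ and the couplings within $I\cup\{o\}$ are uniform within $\delta^2$ of the values above. This preserves (\ref{trap}).
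\item The other variables, except $V_o$, are uniform in small fixed intervals around the wall values.
\item One further small uniform shift is added to all potentials on $\partial I$.
\end{itemize}
The trap is {\em open}, with law $\nu_o$, if $V_o=V_c-i\delta^2$. It is {\em strong} if $V_o=V_c-i$.

Closing an open trap makes $V_o$ Cauchy. With a fixed smooth cutoff that is supported near $V_c$ and equals one close to it, split the resulting law into probability laws:
\be
\nu_{\rm Cauchy}=(1-\varpi)\nu+\varpi\nu_{\rm tail},\qquad \varpi\asymp\delta^2 .\label{split}
\ee
The true law $\mu$ of the core satisfies $\nu\le N\mu$. So $\mu+\rho(\nu_o-\nu)$ is a probability law for $\rho\le1/N$.

For a set $D$, fix all variables outside $D$. Let $S_D$ be the scattering matrix with potential $-i$ and unit couplings on $D$, with its rows and columns in $D$ set to zero. For $v$ supported outside $D$, let $\psi_D$ be the field $GYv$ of this system on $D$. The absorbed power is $T_D(v)=\|v\|^2-\|S_Dv\|^2=4\|\psi_D\|^2$. We need two cases.
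\begin{itemize}
\item[(a)] $D=I\cup\partial I\cup\{o\}$ carries an open or strong trap. Put $\Lambda=P$.
\item[(b)] $D$ is one cell or two adjacent cells, without the four corner sites. Its potentials are bounded, its ports have $\gamma\ge\delta^2$, and its real potentials have joint density at most $N$. Put $\Lambda=N$.
\end{itemize}

\noindent{\bf Lemma 2.} {\em In both cases,}
\[
{\rm(i)}\quad\E\|(S-S_D)v\|^2\le\Lambda T_D(v),\qquad\qquad{\rm(ii)}\quad T_D(v)\le\Lambda\,\E|(Sv)_o|^2 .
\]
{\em In (ii), $o$ is the centre of an open trap. In case (b) this trap has the present or the preceding size, and the rest of $D$ has its true law.}

{\em Proof}. (i) Up to a factor $\Lambda$, we may replace the law of the common shift in (a), or of all real potentials in (b), by standard Cauchy laws. By analyticity, the mean of $S$ between outside ports is then the matrix $S'$ obtained by setting those variables to $-i$. Since $\|Sv\|=\|v\|$,
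\[
\E\|Sv-S'v\|^2=\|v\|^2-\|S'v\|^2 .
\]
Let $O=\partial I$ in (a) and $O=D$ in (b), and eliminate $D\setminus O$. The systems defining $S'$ and $S_D$ differ by a matrix on $O$ of norm at most $\Lambda$. Both have $\gamma\ge1/\Lambda$ on $O$. The resolvent identity and $\|YGY\|\le1$ now bound both $\|v\|^2-\|S'v\|^2$ and $\|(S'-S_D)v\|^2$ by $\Lambda T_D(v)$.

(ii) Delete $o$ from $O$ and from the lattice, and let $G^\circ$ be the resulting Green function. Put
\[
\psi=G^\circ Yv,\qquad \chi=\sum_{y\sim o}J_{oy}G^\circ(\cdot,y),\qquad b=\chi^TYv .
\]
Then $|(Sv)_o|=2\delta|b|/|V_o-\Sigma|$. Every $x\in O$ has an {\em inner} neighbour $y\neq o$, meaning $y\in I$ in (a) and $y$ interior to the rectangle in (b). Set $\delta_*=\delta$ in (a) and $\delta_*=1$ in (b). After conditioning, and at a cost $\Lambda$, the potentials on $O$ and the couplings varied below are independent and uniform. Their intervals have length at least $c$ in (a) and $\delta^2$ in (b).

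By (\ref{weg}), $\|1_OG^\circ1_O\|\le\Lambda$ with probability at least $3/4$. On this event, the resolvent identity and (\ref{trap}) give, on $O$ and its inner neighbours,
\be
|\chi|\le\Lambda\delta_*,\quad|\psi|\le\Lambda\|\psi_D\|,\quad \max_O|\psi|\ge\|\psi_D\|/\Lambda,\quad |V_o-\Sigma|\le\Lambda\delta_*^2 .\label{typ}
\ee

We next bound $\chi(y)$ from below at each inner neighbour $y$. First set $k$ of the couplings to zero, as follows.

In (a), cut the $k\le C\ell^{1/2}$ bonds between $I$ and $\partial I$ within distance $\ell^{1/4}$ of $y$. With probability at least $1-\ell^{-10}$, the cut system has $\|1_OG^\circ1_O\|\le\ell^C$. Then $|\chi(y)-\phi(y)|\le\ell^Ce^{-c\ell^{1/4}}\delta$, so $|\chi(y)|\ge c\delta$.

In (b), cut all bonds at interior sites except those of an interior path from $o$ to $y$. Then $\chi(y)$ is the product of the couplings on the path divided by the determinant of the path, so $|\chi(y)|\ge1/N$.

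As a function of the $k$ couplings, $\chi(y)$ is a ratio of polynomials of degree at most two in each. Normalize the denominator to one at the cut. It is a determinant of size at most $2k$, so (\ref{weg}) for the cut system bounds it by $\Lambda$. A quadratic $r$ satisfies $|r(J)|\ge\alpha|r(0)|$ on a bounded interval, outside a set of length $C\sqrt\alpha$. Apply this to the numerator one variable at a time, with $\alpha=\ell^{-C}$ in (a) and $\alpha=\delta^C$ in (b). In both cases $\alpha^k\ge1/\Lambda$. After a union bound over $y$, with probability at least $1/2$ we have (\ref{typ}) and all $|\chi(y)|\ge\delta_*/\Lambda$.

Let $x$ maximize $|\psi|$ on $O$, with inner neighbour $y$. We have
\[
\partial b/\partial V_x=-\chi(x)\psi(x),\qquad \partial b/\partial J_{xy}=\chi(x)\psi(y)+\chi(y)\psi(x).
\]
One of these has modulus at least $\delta_*\|\psi_D\|/\Lambda$. Within distance $1/\Lambda$ the upper bounds in (\ref{typ}) persist, and the second derivatives are at most $\Lambda\delta_*\|\psi_D\|$. Enlarging $\Lambda$, we get $|b|\ge\delta_*\|\psi_D\|/\Lambda$ either at the given point or after a fixed small step, in either direction, in that coordinate. There are $O(\ell^2)$ such steps, and they preserve volume. So the bound holds with probability at least $c\ell^{-2}$, which proves (ii). $\Box$

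\medskip
{\em Bounded conductance}. Let $L$ be a multiple of $3\ell$ and $\mathcal A_L=\{2L<|x|\le7L\}$. In the {\em open state} $\rho$, the cores of $\mathcal A_L$ have law $\mu+\rho(\nu_o-\nu)$ and the streets have the true law. Outside $\mathcal A_L$ we allow any independent environment, with or without ports. Closing all open traps gives the {\em ideal state} $\rho$.

Consider real functions $|f|\le1$ whose increments across bonds are at most $l$. Suppose the increments are nonzero on at most $n$ bonds, all meeting $\{3L\le|x|\le6L\}$.

\medskip\noindent{\bf Lemma 3.} {\em For every large $\ell$ there is $\rho_\ell>0$ such that, uniformly in $L$ and the environment, the open states satisfy}
\be
\E Q(f)^2\le C(1+l^2n)^2\quad(\rho_\ell e^{-P}\le\rho\le\rho_\ell),\qquad \E M(f)\le e^{P}l^4n\quad(\rho=\rho_\ell).\label{cond}
\ee
{\em The first bound persists under moves.}

{\em Proof}. Let $\Psi$ be either $\Phi=(Q(e^{if})+B)^2$ with $B=32+l^2n$, or $M(f)+l^4n$. Correspondingly, let $d_a$ be $(Q+B)e_a$ or $e_a'$. Then $\sum_ad_a\le C\Psi$ and $Q(e^{if})\asymp Q(f)$.

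For a trap, let $\bar d$ be the sum of $d_o$ over the open and strong states, with $Z$ taken from either state. By (\ref{schur}), the two vectors $u$ are parallel, and the change from strong to open has $|g|\le C\delta^{-1}\|u_{\rm open}\|/\|u_{\rm strong}\|$. Seen from the strong port, $\nu_{\rm tail}$ has a uniformly Lipschitz density. Averaging only over $V_o$, Lemma 1 and Eqs.~(\ref{lip}) and (\ref{split}) give
\be
|\E_{\rm tail}\Psi-\Psi_{\rm open}|\le C\bar d/\delta,\qquad|\E_\nu\Psi-\Psi_{\rm open}|\le C\bar d,\qquad \E_\nu\Phi-\Phi_{\rm open}\le C\delta\bar d.\label{close}
\ee
The last bound uses that Cauchy closing decreases $\Phi$.

Suppose open traps are present with probability $\rho$ per cell. We claim that
\be
\sum_{\rm cells}\E\bar d\le P\,\E\Psi/\rho,\qquad \sum_z\E d_z\le N\,\E\Psi/\rho .\label{comp}
\ee
In each term the trap, or the port $z$, is inserted. The second bound applies when $z$ shares a set $D$ of type (b) with one of the cells, and the rest of $D$ has its true law with probability at least $1/N$.

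To prove the claim, apply (i) and then (ii) of Lemma 2. This compares $\E|u\cdot v|^2$ at the given port with the same quantity at the open trap, for every fixed $v$ outside $D$. Coordinate vectors $v$ handle $e$ and $\mu_4$. The factor $Q+B$ varies by at most a factor $C|D|$, since changes in $D$ alter $S$ by rank $O(|D|)$.

For $\|Z\bar u\|$, take for $v$ the conjugated rows of the matrix $Z_D$ built from $S_D$. The replacement error is controlled by (i), because
\[
\|Z-Z_D\|_2^2\le16\sum_jf_j^4\,\|(S-S_D)_{\cdot j}\|^2 .
\]
The variation of $f$ inside the sets $D$ is absorbed by the terms $l^2n$ and $l^4n$ in $\Psi$. Summing $d_a$ over the open traps proves (\ref{comp}).

Now fix a large initial size $\ell_0$ and a small $\rho_{\ell_0}$. Replace the potential by $-i$ at every street site of $\mathcal A_L$ except its four outer corners. Modify $f$ to be constant on each core and its neighbouring sites. This changes $\sqrt Q$ by at most $Cl\sqrt n$ and $\sqrt M$ by at most $Cl^2\sqrt n$, up to a constant factor. The commutator $[H,f]$ then lives on absorbing sites. From $[f,G]=G[H,f]G$, its iterate and $\|YGY\|\le1$, we get $Q\le Cl^2n$ and $M\le Cl^4n$.

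Keep each street absorber with probability $\beta$, and lower $\beta$ from $1$ to $0$. By (\ref{lip}), $|\partial_\beta\E\Psi|\le C\sum_z\E d_z$. This is at most $C\E\Psi$, directly for $\beta\ge1/2$ and by (\ref{comp}) for $\beta\le1/2$. So removing the absorbers costs a constant factor.

To pass to the next size, add its open traps with probability $\rho'$. That is, add $\rho'(\nu_o'-\nu')$ to the law of each new core, which is an old cell. Let $\rho$ be the old density, and let $N$ belong to the new size. By (\ref{close}) and (\ref{comp}), raising $\rho'$ to $\rho/N^2$ costs a factor $e^{C/N}$.

Then lower the old density $\tilde\rho$ from $\rho$ to zero. The growth rate of $\log\E\Psi$ is at most $C\min(P/\tilde\rho,N/\rho')$, with an extra factor $\delta$ for $\Phi$. Its integral is at most $CP(1+3\log N)$, which is again of type $P$. Since $\delta P$ and $1/N$ are summable over the sizes, (\ref{cond}) follows at $\rho_\ell$. Thinning further by $e^{-P}$ changes $\log\E\Phi$ by at most $\delta P$. $\Box$

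\medskip
{\em Loss of conductance}. Let $F^1$ equal $0$ for $|x|\le3L$ and $1$ for $|x|\ge6L$, and be linear in $|x|$ in between. Put $F^{1+i}=F^1(1-F^1)(1+x_i/6L)$ for $i=1,2$. The map $F=(F^1,F^2,F^3)$ collapses the inside and the outside to two {\em poles}. Away from them it is bi-Lipschitz in $x/L$.

\medskip\noindent{\bf Lemma 4.} {\em For every $\eta_0>0$ there is $\theta>0$ such that the following holds for large $L$. If an open state obeys the first bound in (\ref{cond}) and $\sum_i\E M(F^i)\le\theta$, then the ideal state has $\E T(|x|\le2L,\,|x|>7L)\le\eta_0$.}

{\em Proof}. Moves may be chosen adaptively without changing the final law, because harmonic measures compose. Throughout, $Q,e,X$ refer to $F$, and distances are measured between values of $F$. Let $K^i=S^*F^iS-F^i$. Then $K_{aa}=X_a$, and row $a$ of $K$ has squared norm $e_a$.

{\em The procedure.} Fix a small $\eta$ and a large $D_1$, and put $t_0=D_1^{-4}$. The constants $\Lambda_1,D_2,\Lambda_2,c_1,c_2$ are chosen below, in this order. We run stages $r$, doubling $r$ each time. The first $r$ is so small that $r^2$ times the number of open traps is at most one. In stage $r$, apply the following rules to these ports until none applies.
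\begin{enumerate}
\item If $e_a\le r^2t_a$, close $a$.
\item If $t_a<t_0$ and $e_a\le D_1^2r^2t_a$, move $a$ to the boundary of the region $0<t_a<2t_0$.
\item Suppose ports $j\ne a$ and $b$ have energies $e\le\Lambda_1r^2$, mutual distances at most $(D_1+D_2)r$, and $|S_{ja}S_{jb}K^i_{ba}|\ge c_1r$ for some $i$. Move each of them once, $j$ last, with $z$ uniform on a small circle $|z|=\varrho$. Use this rule at most $\lfloor c_2/r^2\rfloor$ times.
\end{enumerate}

{\em Rule 3 lowers $Q$ by at least $cr^2$ in the mean.} Let $\mathbf z$ be the diagonal matrix of the moves already made. A wave injected at $j$ has incoming amplitudes $\alpha=(1-\mathbf zS)^{-1}1_j$ and outgoing amplitudes $S\alpha$. Hence the new drift at $j$ is $\alpha^*K\alpha$.

If $a,b,j$ are distinct, its Fourier coefficient along $\bar z_bz_a$ is $\varrho^2\bar S_{bj}K_{ba}S_{aj}+O(\varrho^3r)$. If $b=j$, its coefficient along $z_a$ is $\varrho K_{ja}S_{aj}+O(\varrho^2r)$. If $b=a$, then $|X_a|\ge c_1r$ already. For small $\varrho$, Eq.~(\ref{gain}) with $\kappa\ge\varrho^2$ proves the claim.

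The same amplitudes show that each moved port has $e\le C'r^2$. We choose $c_2$ so that these moves contribute at most $r^2$ to $\sum\kappa e^2$ in the stage.

{\em Cost of a stage.} Let $\mathcal N$ be the sum of $t_a$ over the movable ports at the start of the stage. Rule 1 of the preceding stage gives $\E\mathcal N\le C/r^2$. Apply (\ref{gain}) to a function taking orthonormal values on these ports and zero elsewhere. This gives $\E\sum\kappa t^2\le\E\mathcal N$, so rule 1 contributes at most $Cr^2$ to $\E\sum\kappa e^2$.

For rule 2, Eq.~(\ref{schur}) gives $t_a=1-|z_*|^2$ and $|g|t_a=|\Delta z_*|$, where $z_*=(V-\bar\Sigma)/(V-\Sigma)$. The move is therefore the exit from an annulus. The port survives with probability $\log(1-t_a)/\log(1-2t_0)\le t_a/2t_0\le1/2$, and $\kappa t_a^2=t_a-\E t_a^{\rm new}\le2t_0t_a$. In particular, each stage terminates almost surely.

Each $t_a=Q(1_a)$ is a supermartingale. So the mean of $t_a$ at its first use in rule 2 is at most its value at the start of the stage. Summing the geometric series of later uses gives $\E\sum\kappa t^2\le4t_0\E\mathcal N$ for rule 2. Since $t_0D_1^4=1$, all moves up to the end of stage $r$ obey
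\be
\E\sum\kappa e^2\le Cr^2,\label{cost}
\ee
with $C$ independent of the chosen constants.

{\em Long jumps.} Let $\varphi=(Re^{iF^i/R})_i$ and $\mathcal J=Q(F)-Q(\varphi)\ge0$. Initially $\E\mathcal J\le\theta/R^2$. The part of $Q$ due to jumps longer than $5R$ is at most $2\mathcal J$. Taylor's formula gives $|X_a(\varphi)|\le|X_a|+e_a/2R$. By (\ref{gain}), (\ref{cost}) and Cauchy--Schwarz,
\[
\E\mathcal J\le\theta/R^2+Cr/R+Cr^2/R^2 .
\]
Choose $D_1$ large and suppose $\theta\le r^2$. Then jumps longer than $D_1r/2$ carry mean energy at most $\eta^5$. At the end of the stage, any movable port with $t_a<t_0$ has $e_a>D_1^2r^2t_a$. At least three quarters of its energy lies in such jumps.

{\em Crowded regions.} Let $R=D_ir$. For $y\in R\mathbb Z^3$, let $\mathcal E_y$ be the energy of jumps shorter than $R$ that start within $2R$ of $y$. Only $O(R^{-2})$ points $y$ matter. Apply (\ref{cond}) to the components of $(F-y)/4R$, cut off between distances $3R$ and $4R$.

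The points $y$ within $\eta^5$ of a pole then contribute at most $C\eta^5$ to $\sum_y\E\mathcal E_y$, when $R\le\eta^5$. The others have $\E\mathcal E_y^2\le C_\eta R^4$, so that
\[
\sum_y\E[\mathcal E_y;\ \mathcal E_y>sR^2]\le C_\eta/s .
\]
Call a movable port {\em good} if $t_a\ge t_0$ and the total energy within distance $D_ir$ of it is at most $\Lambda_ir^2$, for $i=1,2$. Take $\Lambda_i$ large, depending only on $D_i$ and $\eta$. The last bound and the bound on long jumps show that, for small $r$, all other ports carry mean energy at most $C\eta^5$. Since good ports have $e_a>t_0r^2$, each has at most $n_i=\Lambda_i/t_0$ good ports within $D_ir$.

{\em Existence of a triple.} Put $\mathcal C=[F,S]=SK$, so that $\|\mathcal C\|_2^2=2Q$. Let $\mathcal C'$ keep the entries between good ports at distance at most $D_1r$. Outside an event of probability $C\eta$, we have $2Q\le1/\eta$, and the long jumps and the ports that are not good carry energy at most $\eta^4$. Suppose in addition that $2Q\ge\eta$. Then
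\[
\eta-3\eta^4\le\|\mathcal C'\|_2^2=\sum_{j,a,b}\bar{\mathcal C}'_{ja}\cdot S_{jb}K_{ba}.
\]
The terms with $b$ not good contribute at most $\eta^{3/2}$. Since $\|\mathcal C'\|\le Cn_1D_1r$, those with $b$ farther than $D_2r$ from $j$ contribute at most $Cn_1D_1/(\eta D_2)$. Choose $D_2$ to make this at most $\eta/4$.

At most $n_1n_2/(\eta t_0r^2)$ triples remain, and $|\mathcal C'_{ja}|\le D_1r|S_{ja}|$. So one of them satisfies rule 3, for a suitable $c_1$ independent of $r$. As the stage has ended, its quota must be exhausted.

{\em Conclusion.} A stage lowers $\E Q$ by at least a fixed $c>0$ times the probability of exhausting its quota. Initially $\E Q\le C$. Among a fixed large number of consecutive small dyadic values of $r$, one therefore has exhaustion probability at most $\eta$. Take $\theta$ below the smallest of these $r^2$. At that stage ${\rm Prob}(2Q\ge\eta)\le C\eta$, so (\ref{cond}) gives $\E Q\le C\sqrt\eta$. Closing the remaining ports lowers $\E Q$ further, and $T\le Q$. $\Box$

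\medskip
Let $R(\rho)$ be the least positive multiple of $3\ell$ such that $\sum_i\E M(F^i)\le\theta R(\rho)^2/L^2$ in the open state $\rho$, for all $L$ and all environments. Lemma 4 applies to every $L\ge R(\rho)$, and Lemma 3 gives $R(\rho_\ell)\le e^P$.

\medskip\noindent{\bf Lemma 5.} {\em Fix $\eta_0$ small enough, take $\rho$ as in Lemma 3, and let $R=R(\rho)$. If $\{2R<|x|\le7^kR\}$ is in the ideal state $\rho$, then in any independent environment
\be
\E T(|x|\le2R,\,|x|>7^kR)\le C7^{-10k}.\label{series}
\ee
If the whole box $|x|\le2\cdot7^kR$ is in that state, then $\E|G(x,y)|^{1/2}\le C7^{-18k}$ for $x$ in a tetramer at its centre and $y$ on its boundary.}

{\em Proof}. Put $L_i=7^iR$, and let $\mathcal P_i$ be the street sites of $\{L_i<|x|\le2L_i\}$. Switching on the probe $\mathcal P_i$ means giving these sites absorption $\gamma=1/L_i$. Choose a cutoff $\chi$ from $1$ inside to $0$ outside that varies only on bonds within $\mathcal P_i$, with increments at most $C\gamma$. Let $U$ and $W$ be sets of ports inside and outside. With the probe on, $\|1_{\mathcal P_i}G1_{\mathcal P_i}\|\le1/\gamma$, and three facts follow.

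First, $\chi G-G\chi=G[H,\chi]G$ gives $T(U,W)\le CT(U,\mathcal P_i)T(\mathcal P_i,W)$.

Second, changing the system beyond the probe turns the field $\psi$ of a source in $U$ into $\chi\psi-G'[H,\chi]\psi$. So $T(U,\mathcal P_i)$ changes by a bounded factor. The same holds for $T(\mathcal P_i,W)$ under changes inside.

Third, a common shift $|s|\le\gamma$ of the potentials on $\mathcal P_i$ changes both transmissions by bounded factors.

Now replace the absorption by a real shift $s$. Then $G$ changes by
\[
-G1_{\mathcal P_i}\big[(s+i\gamma)-(s+i\gamma)^2(\mathcal K+s)^{-1}\big]1_{\mathcal P_i}G,
\]
where $\mathcal K$ is the Schur complement on $\mathcal P_i$ without the probe. By (\ref{weak}) and the first fact, the average of $T_{\rm off}(U,W)^{1/4}$ over $|s|\le\gamma$ is at most $C[T(U,\mathcal P_i)T(\mathcal P_i,W)]^{1/4}$.

The density $\pi$ of the potentials on $\mathcal P_i$, given the tetramer values, obeys $\pi(V)\le\pi(V-s)+\int_{-\gamma}^\gamma|\partial_{s'}\pi(V+s')|ds'$. With the third fact, averaging over these potentials gives
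\[
\E T_{\rm off}(U,W)^{1/4}\le C\,\E\,\Pi_i\,[T(U,\mathcal P_i)T(\mathcal P_i,W)]^{1/4},\qquad \Pi_i=1+\gamma\Big|\sum_{x\in\mathcal P_i}\frac{p'}{p}(\sigma_x)\Big| .
\]
Since $|\mathcal P_i|\le CL_i^2$, we have $\E\Pi_i^2\le C$.

Apply this for $i=1,\dots,k-1$, each time truncating the system beyond the probe by the second fact. We obtain
\[
\E T^{1/4}\le C^k\,\E\prod_i\Pi_i\prod_{i=0}^{k-1}T_i^{1/4},
\]
where $T_i$ is the transmission across $\mathcal A_{L_i}$ in its truncated system. The even $T_i$ are mutually independent, as are the odd $T_i$, and as are the $\Pi_i$. H\"older's inequality with exponents $4,4,2$ and Lemma 4 give $\E T^{1/4}\le(C\eta_0^{1/4})^k\le7^{-18k}$. Interpolation with $\E T^2\le C$ gives (\ref{series}).

For $G(x,y)$ the argument is the same. The two end factors are now bounded by ${\rm Im}\,G(x,x)$ and ${\rm Im}\,G(y,y)$. These have bounded means, because $x$ and $y$ are street sites. $\Box$

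\medskip
The ideal state contains unphysical Cauchy tails. We now make them rare while $R$ grows much more slowly.

\medskip\noindent{\bf Lemma 6.} {\em There is $C_1$ such that, for every fixed $\tau\ge1$, all large $\ell$ and $\rho$ as in Lemma 3, $R(\rho e^{-\tau})^2\le C_1\tau R(\rho)^2$.}

{\em Proof}. Write $R=R(\rho)$ and $f=F^i$. Close the open traps at unit rate for a time $\tau$. By (\ref{one}), closing $a$ changes $M$ in the mean by $(3\mu_2^2-4\mu_1\mu_3)/t_a\le7\mu_4$. Outside $\{3L\le|x|\le6L\}$, $f_a$ is an extreme value of $f$. There $\mu_2^2\le\mu_1\mu_3$, so the change is not positive.

Cover the remaining region by $O(1+L^2/R^2)$ boxes of radius $2R$ centred at cell corners. Jumps of lattice length at most $CR$ contribute at most $C(R/L)^2Q$ to $\sum_a\mu_4$.

For longer jumps, the mean transmission from a box to distance $7^kR\le L$ can only increase if we close the traps in between, because $A$ is a martingale. Equation (\ref{series}) then applies, and each box contributes at most $C(R/L)^4\sum_k7^{4k-10k}$. Hence $\E M\le C\tau R^2/L^2$ at time $\tau$.

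By (\ref{split}), the cores now have the law
\[
\mu+\rho e^{-\tau}(\nu_o-\nu)+\beta(\nu_{\rm tail}-\nu),\qquad\beta\le C\delta^2\rho .
\]
Lower $\beta$ to zero. By (\ref{close}) and the first bound in (\ref{comp}), this changes $\log\E(M+l^4n)$ by at most $C\delta Pe^\tau\le1$. $\Box$

\medskip
{\em Disordered transport}. Choose $\tau$ with $e^\tau\ge2(C_1\tau)^{30}$, and then $\ell$ large. Each use of Lemma 6 at least halves $\rho R(\rho)^{60}$. After $O(P)$ uses, still within the range of Lemma 3, we have $\rho\le R^{-60}$.

Take $R\le7^k<7R$ and the box $\mathcal B$ of radius $\mathcal L=2\cdot7^kR$. The ideal and the true array can be coupled to agree in $\mathcal B$, except with probability $C\rho\mathcal L^2$. Lemma 5 and the bound $\E|G|^{3/4}\le C$ from (\ref{weg}) give, for the true array,
\be
\E|G_{\mathcal B}(x,y)|^{1/2}<\mathcal L^{-8}\label{start}
\ee
for central $x$ and boundary $y$. Here $\mathcal L\ge\ell$ is as large as we wish.

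If (\ref{inside}) fails, then $J_{xy}/V_x\le V_{\min}/4V_x$. Expand $G_{\mathcal B}$ in walks. Every distinct site visited contributes a mean factor at most $c<1$ relative to the simple random walk. Thus $\E G_{\mathcal B}(x,y)\le C\mathcal L^2c^{\mathcal L}$, and (\ref{start}) holds again.

By continuity and uniform integrability, (\ref{start}) extends to a neighbourhood of $\zeta$. Finitely many such neighbourhoods cover a compact interval in $(0,\infty)$ that contains all possible values of $\Omega^{-2}$.

Let $G$ belong to a much larger box, and put $s=1/4$. Surround $x$ by a translate of $\mathcal B$ and one further layer of tetramers. Let $G_{\rm out}$ belong to the complement. For $y$ in that complement, the resolvent identity gives
\[
G(x,y)=\sum G_{\mathcal B}(x,u)J_{uu'}G(u',v)J_{vv'}G_{\rm out}(v',y),
\]
\[
|G_{\rm out}(v',y)|\le|G(v',y)|+C\sum|G_{\rm out}(v',z')||G(z,y)|,
\]
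where the sums run over boundary bonds, and $u',v,z$ lie in the layer. In the first formula, average the middle factor over $V_{u'},V_v$ using (\ref{weg}). The other two factors are independent.

In the second, average over $V_{v'},V_{z'}$ and use Cauchy--Schwarz. In these variables, $G(z,y)$ is a ratio of polynomials that are affine in each. Such a polynomial has all moments of order above $-1$ comparable to the corresponding power of its largest coefficient. So $(\E|G|^{2s})^{1/2}\le C\E|G|^s$ for this average. Altogether,
\[
\E|G(x,y)|^s\le C\mathcal L^{3-4}\max_{|z-x|\le2\mathcal L}\E|G(z,y)|^s .
\]
Iteration gives $\E|G(x,y)|^s\le Ce^{-c|x-y|}$, uniformly in $\zeta$.

Let $q^\alpha$ be the modes of the large box, normalized by $\sum_n\omega_n^2(q^\alpha_n)^2=1$. Their frequencies are almost surely distinct. Vary $\omega_x^2$ alone. Then
\[
d\zeta_\alpha/d\omega_x^2=-\zeta_\alpha(q^\alpha_x)^2,\qquad q_y^\alpha/q^\alpha_x=r(\zeta_\alpha),
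\]
where $r(\zeta)=G(x,y)/G(x,x)$ does not depend on $\omega_x^2$. Each $\zeta$ is an eigenvalue for at most one $\omega_x^2$. If that value is admissible, then $|1/G(x,x)|\le C$ for every admissible value, so $|r|\le C|G(x,y)|$. Changing variables,
\[
\E\sum_\alpha|q_x^\alpha|^{2-s}|q^\alpha_y|^s\le C\int\E|G(x,y)|^sd\zeta .
\]
By Cauchy--Schwarz and the same bound with $x,y$ exchanged, $\E\sum_\alpha|q^\alpha_xq^\alpha_y|\le Ce^{-c|x-y|}$. Expand the solution in modes, let the box grow, and apply Fatou's lemma. This proves the first bound in (\ref{main}).

Conservation of energy bounds all $q_n$ and $\dot q_n$, so $\E\sup_t|h_n|\le Ce^{-|n|/\xi}$. Hence there is a random radius $n_0$, with exponential tails, beyond which $\sup_t|h_n|\le e^{-|n|/2\xi}$. After enlarging $n_0$ by a constant, at least half of the energy stays within that radius. Therefore $\sum_nh_n^2\ge c/n_0^2$ and ${\rm MSD}\le Cn_0^2$ at all times. This proves the second bound. Nothing in the argument changes for single-site units. $\Box$

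\medskip
{\em Conclusions}. Under condition (\ref{contrast}), a planar SRR array with tetramer or monomer disorder and any nonzero tolerance confines magnetic energy for all time. The transport exponent is zero in both windows of Ref.~\cite{MM}, and a single tetramer has no transparent frequency inside the band. Growth such as $t^{0.26}$ can only be a transient in these arrays.

The proof uses both tolerances, so it does not cover the idealized case $\epsilon=0$ that was simulated in Ref.~\cite{MM}. Nor does it cover windows too narrow for (\ref{contrast}), and it gives no practical estimate of $\xi$.

\end{document}
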